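\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,float}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Problem}
\floatstyle{boxed}\newfloat{Algorithm}{ht}{alg}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ten}{Ten}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\poly}{poly}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\bm p}
\newcommand{\norm}[1]{\lVert#1\rVert}
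\newcommand{\ip}[1]{\langle#1\rangle}

\title{High-precision algorithms for tensor scaling and quantum marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that scales a tensor of any format to within $\eps$ of any feasible target spectra in $\poly(N,\log\frac1\eps)/\sqrt{\delta+\eps}$ arithmetic operations. Here $N$ is the input size and $\delta\geq0$ is the smallest gap between consecutive target eigenvalues. The algorithm of B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson has a bound of $\poly(N)/\eps^2$ iterations. We lower the exponent of $1/\eps$ on every input, to $1/2$ for arithmetic operations and to $3/2$ for bit operations. When $\delta$ is inverse polynomial, we obtain the exponential convergence rate that they asked for.

For the one-body quantum marginal problem, the bound $\poly(N,\log\frac1\eps)/\sqrt{\delta+\eps}$ holds for bit operations. Hence exact membership in the Kronecker polytope can be decided in randomized polynomial time for all points with inverse polynomial gaps, however close they are to the boundary. The case of degenerate spectra remains open.

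We reduce the problem to minimizing an ordinary convex function, whose values are themselves minima over a non-commutative group. The main step evaluates this function at exponentially distant points in polynomially many operations.
\end{abstract}

\section{Introduction and summary of results}

\subsection{Moment polytopes}

The following questions come from three different fields.
\begin{enumerate}
\item \textbf{Many-body physics:} Is there a pure state of $d$ particles whose one-particle reduced states have given eigenvalues?
\item \textbf{Entanglement:} Can a given state be brought arbitrarily close to such a state by invertible local operations?
\item \textbf{Representation theory:} Given partitions $\lambda,\mu,\nu$, is the Kronecker coefficient $g(s\lambda,s\mu,s\nu)$ positive for some $s\geq1$?
\end{enumerate}
Each asks whether a point lies in a \emph{moment polytope}. Scaling algorithms answer such questions up to an error $\eps$ in time polynomial in $1/\eps$. An exact answer is guaranteed only when $\eps$ is exponentially small. The dependence on $\eps$ is therefore the obstacle to polynomial time decision algorithms, and it is the subject of this paper.

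\subsection{Our setting}

We use the notation of \cite{BFG18}. The group $G=\GL(n_1)\times\dots\times\GL(n_d)$ acts on the last $d$ factors of $\Ten(n_0;n_1,\dots,n_d)=\CC^{n_0}\otimes\dots\otimes\CC^{n_d}$. We assume $n_1,\dots,n_d\geq2$, since factors of dimension one can be dropped. The $i$-th \emph{marginal} $\rho_Y^{(i)}$ of a tensor $Y$ is the Gram matrix of its $i$-th flattening, and $\spec$ lists eigenvalues in non-increasing order.

A \emph{target} is a tuple $\p=(\p^{(1)},\dots,\p^{(d)})$ of non-increasing probability vectors. The marginals of $Y$ are \emph{$\eps$-close} to $\p$ if $\norm{\spec\rho_Y^{(i)}-\p^{(i)}}_1\leq\eps$ for all $i$. The targets attained by unit vectors in $\overline{G\cdot X}$ form the moment polytope $\Delta(X)$. Those attained by arbitrary unit vectors with $n_0=1$ form the polytope $\Delta(1;n_1,\dots,n_d)$, which for $d=3$ is the Kronecker polytope.

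\begin{prb}[Tensor scaling]\label{prb:scaling}
Given $X$ with Gaussian integer entries, a rational $\p\in\Delta(X)$, and $\eps\in(0,1)$, find $g\in G$ such that the marginals of $g\cdot X$ are $\eps$-close to $\p$.
\end{prb}

\begin{prb}[One-body quantum marginal problem]\label{prb:qmp}
Given a rational $\p\in\Delta(1;n_1,\dots,n_d)$ and $\eps\in(0,1)$, find $Y\in\Ten(1;n_1,\dots,n_d)$ whose marginals are $\eps$-close to $\p$.
\end{prb}

We write $N$ for $n_0\cdots n_d$ plus the bit size of $\p$ and, if present, of $X$. The \emph{gap} of the target is
\[
 \delta=\min\{p^{(i)}_j-p^{(i)}_{j+1}:1\leq i\leq d,\ 1\leq j<n_i\}.
\]
It does not depend on $X$. All but a fraction $\delta_0\sum_in_i^3$ of the targets, by volume, have $\delta\geq\delta_0$.

\subsection{Prior work}

Alternating minimization was analyzed for uniform targets in \cite{BGO18} and for $d=2$ in \cite{Fra18}. The main theorem of B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson \cite[Theorems 1.7 and 1.13]{BFG18} solves Problem~\ref{prb:scaling} in general, by a randomized algorithm with $\poly(N)/\eps^2$ iterations. Their first open problem is to make the dependence polynomial in $\log(1/\eps)$.

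Such a dependence is known for commutative groups (see, e.g., \cite{SV19}) and for $d=2$ with uniform targets \cite{AGL18}. The general theory of \cite{BFG19} gives a first order method for arbitrary targets, again with rate $\eps^{-2}$. It also gives a second order method for uniform targets, which is polynomial in $\log(1/\eps)$ and in the inverse of the weight margin. The interior-point method of \cite{HNW23} depends linearly on a bound for the distance to an approximate minimizer. Franks and Reichenbach \cite{FR21} showed that for $3$-tensors the margin is exponentially small and this distance can be exponentially large. Most recently, Do\u{g}an, Sakabe and Walter \cite{DSW26} optimized symmetric convex functions over moment polytopes by a first order method, in a number of steps polynomial in $1/\eps$.

Membership in the Kronecker polytope is in $\mathsf{NP}\cap\mathsf{coNP}$ \cite{BCMW17}. For $d\geq3$ and general formats, we know of no earlier algorithm for either problem above that is polynomial in $N$ and $\log(1/\eps)$, even when $\delta\geq1/\poly(N)$.

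\subsection{Summary of results}

All our algorithms are randomized. They test their output, so a returned solution is always correct, and on a feasible instance they return one with probability at least $1/2$. An \emph{arithmetic operation} is an addition, subtraction, multiplication, division or comparison of rational numbers.

\begin{thm}[Tensor scaling]\label{thm:main}
Problem~\ref{prb:scaling} can be solved with
\[
 \frac{\poly(N,\log\frac1\eps)}{\sqrt{\delta+\eps}}\ \text{ arithmetic operations,}\qquad\text{or with}\qquad
 \frac{\poly(N,\log\frac1\eps)}{\eps\sqrt{\delta+\eps}}\ \text{ bit operations.}
\]
\end{thm}

There is no assumption on $X$ or $\p$. For $\delta=0$ the exponents of $1/\eps$ are $1/2$ and $3/2$. The two bounds differ because the entries of $g$ may have about $1/\eps$ digits. In the quantum marginal problem no group element has to be stored, and this loss can be avoided.

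\begin{thm}[Quantum marginals]\label{thm:qmp}
Problem~\ref{prb:qmp} can be solved with $\poly(N,\log\frac1\eps)/\sqrt{\delta+\eps}$ bit operations.
\end{thm}

By \cite[Theorem 1.12]{BFG18}, there is an $\eps_0=2^{-\poly(N)}$ such that $\p\in\Delta(Y)$ whenever the marginals of $Y$ are $\eps_0$-close to $\p$. Taking $\eps=\eps_0$ gives exact decision algorithms.

\begin{cor}[Exact membership]\label{cor:exact}
Let $\delta>0$. With one-sided error, one can decide whether $\p\in\Delta(X)$ in $\poly(N)/\sqrt\delta$ arithmetic operations, and whether $\p\in\Delta(1;n_1,\dots,n_d)$ in $\poly(N)/\sqrt\delta$ bit operations.
\end{cor}

For partitions $\lambda,\mu,\nu$ of $k$, some $g(s\lambda,s\mu,s\nu)$ is positive if and only if $(\lambda,\mu,\nu)/k$ lies in the Kronecker polytope \cite[Section 1.2]{BFG18}. Taking the numbers of parts as the format, we get the following.

\begin{cor}[Kronecker coefficients]
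Let $\lambda,\mu,\nu$ be partitions of $k$, each into at most $n$ distinct parts. Whether $g(s\lambda,s\mu,s\nu)>0$ for some $s\geq1$ can be decided in randomized time $\poly(n,\log k)\sqrt k$. In particular, for such partitions written in unary the problem is in $\mathsf{RP}$.
\end{cor}

\subsection{Simple example: array scaling}

Suppose that we scale by diagonal matrices only. Then we have to minimize a convex function of the form $F(h)=\sum_\omega|v_\omega|^2e^{2\omega\cdot h}$ minus a linear term. Approximate minimizers may have exponentially large norm. This does not trouble the ellipsoid method, because $F$ is easy to evaluate at such points and the number of queries is logarithmic in the radius.

We will imitate this, with $F(h)$ replaced by a minimum over a non-commutative group. The difficulty then moves into the evaluation of $F$. Some coordinates are multiplied by $e^x$ with $x$ exponentially large. The minimizer keeps them bounded by a change of basis that cancels them to accuracy $e^{-x}$, and we have to find that change of basis.

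\subsection{Techniques and proof overview}

We append auxiliary matrices to the tensor and obtain a vector $v$, on which a larger product $\cG$ of general linear groups acts. The target becomes a linear form $\theta^*$ on the space $\ft$ of tuples of real scalar matrices. Let $\cS\subseteq\cG$ be the product of the special linear groups, and put
\[
 F_v(h)=\inf_{g\in\cS}\norm{ge^hv}^2\qquad(h\in\ft).
\]
This is a convex function on a Euclidean space. We keep $v$ \emph{balanced}, that is, of minimal norm in its $\cS$-orbit. Then $\theta_v(h)=\ip{v,hv}$ encodes the current spectra, and
\[
 D(h)=F_v(h)-F_v(0)-2\theta_v(h)\geq0.
\]

The auxiliary matrices make the action of $\cS$ well conditioned: $\norm{Av}\geq\sigma\norm A$ on its Lie algebra, where $\sigma^2$ is comparable to the current gap. The remaining ill-conditioning is in $\ft$, where we can use the ellipsoid method. Our main technical result, Proposition~\ref{prp:oracle}, evaluates $F_v$ on the whole set $\{D\leq r^2\}$, where $r=\sigma/\poly(N)$. This set can be exponentially long, and it replaces the usual trust region.

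\begin{Algorithm}
\textbf{Input:} $X$, $\p$, $\eps$. The parameters $\kappa,\xi,\Lambda,T$ and $\gamma\approx\delta+\eps$ are fixed in Sections~\ref{sec:action} and~\ref{sec:analysis}.
\begin{enumerate}
\item Apply a random change of basis to $X$ and form the vector $v_0$ of Section~\ref{sec:potential}. Let $v$ be a balanced vector in $\cS v_0$.
\item Repeat $T$ times:
\begin{itemize}
\item Choose $\sigma$ as in \eqref{eq:sigma}. Put $r=\kappa\sigma$ and $\tau=r^2/\sqrt\gamma$.
\item By the ellipsoid method, find a feasible $h\in\ft$ within $\xi$ of the optimal value of
\begin{equation}\label{eq:program}
 \max\ \{\,2\tau(\theta^*-\theta_v)(h)-D(h)\ :\ D(h)\leq r^2,\ \norm h\leq\Lambda\,\}.
\end{equation}
\item Replace $v$ by a balanced vector in $\cS e^hv$.
\end{itemize}
\item Test the marginals of the tensor component of $v$. If they pass, output its scaling.
\end{enumerate}
\caption{Scaling algorithm for Theorem~\ref{thm:main}}\label{alg:main}
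\end{Algorithm}

The analysis of Algorithm~\ref{alg:main} uses a potential $\Gamma\geq0$ and has three steps.
\begin{enumerate}
\item \textbf{Initial bound:} $\Gamma$ is polynomially bounded at the start.
\item \textbf{Invariant:} $\theta_v$ stays near a straight segment ending at $\theta^*$, so the gaps do not collapse.
\item \textbf{Progress per stage:} Either $\theta_v$ covers a fraction $\tau/2$ of the remaining segment, or $\Gamma$ drops by $\sqrt\gamma/2$.
\end{enumerate}

Several ingredients are taken from earlier work. The random start and the initial bound rest on the highest weight vector estimates of \cite{BFG18}. Encoding a spectrum by a chain of linear maps is standard for quivers \cite{CBG02}. Our matrices $R$ below are a version of the norm regularizers of \cite{AGL18,BFG19}. The conjugation in Lemma~\ref{lem:shadow} is of Schrieffer--Wolff type \cite{SW66}. What we believe to be new is the evaluation procedure and its use in Algorithm~\ref{alg:main}.

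\subsection{Conclusions and open problems}

We answer the question of \cite{BFG18} for targets with inverse polynomial gap. For a given tensor the answer is in arithmetic operations, and for quantum marginals it is in bit operations. We do not obtain a polylogarithmic bound when $\delta$ is zero or exponentially small. In particular, the null cone problem for tensors and unrestricted membership in the Kronecker polytope remain open. Our polynomial in $N$ is also much larger than that of alternating minimization.

\subsection{Roadmap of the paper}

Section~\ref{sec:action} introduces the auxiliary action and the potential. Section~\ref{sec:oracle} shows how to evaluate $F_v$. Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}, and Section~\ref{sec:qmp} proves Theorem~\ref{thm:qmp}.

\section{An auxiliary group action}\label{sec:action}

From now on, \emph{both $a\lesssim b$ and $a=O(b)$ mean $\norm a\leq N^Cb$} for an absolute constant $C$. Unmarked norms are Euclidean or Frobenius norms. We use two small parameters,
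\[
 \kappa=N^{-c_1},\qquad \xi=(\eps/N)^{c_2},\qquad\text{and we put}\quad L=\log(1/\xi).
\]
The implied constants in Sections~\ref{sec:action} and~\ref{sec:oracle} do not depend on $c_1$, which is chosen large in terms of them. The constant $c_2$ is chosen last. We round $\eps,\kappa,\xi$ to powers of $4$, and let $\gamma$ be a power of $4$ within a factor $4$ of $\delta+\eps$.

\subsection{The action}

Let $\cG=\CC^*\times\prod_{i=1}^d\prod_{j=1}^{n_i}\GL(j)$. Let $\cS=\prod_i\prod_j\SL(j)$, with Lie algebra $\fs$, and let $\ft\subseteq\operatorname{Lie}\cG$ consist of the tuples of real scalar matrices. We usually describe a single $i$, omit that index, and write $n=n_i$.

A vector $v\in\cV$ consists of a tensor $Y$ and, for each $i$, an $n\times n$ matrix $R$ and $j\times(j+1)$ matrices $Z_j$ for $1\leq j<n$. The element $g=(s,(g^{(i)}_j))\in\cG$ acts by
\[
 Y\mapsto s\,(g^{(1)}_{n_1},\dots,g^{(d)}_{n_d})\cdot Y,\qquad R\mapsto g_nR,\qquad Z_j\mapsto g_jZ_jg_{j+1}^{-1}.
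\]
We write $Av$ for the action of the Lie algebra. It respects adjoints, and $\norm{Av}\lesssim\norm A\norm v$. The element $I\in\ft$ with first component $1-d$ and scalar $n-j+1$ in the block $\GL(j)$ acts as the identity of $\cV$.

We call $v$ \emph{balanced} if $\ip{v,Av}=0$ for all $A\in\fs$. With $Z_0=0$, this means that there are real numbers $\theta_j=\theta_j^{(i)}$ with
\begin{equation}\label{eq:balanced}
 Z_jZ_j^\dagger-Z_{j-1}^\dagger Z_{j-1}=\theta_j\mathbf 1\quad(j<n),\qquad
 \rho_Y+RR^\dagger-Z_{n-1}^\dagger Z_{n-1}=\theta_n\mathbf 1.
\end{equation}
Put $\theta_0=\norm Y^2$. We identify these numbers with the form $\theta_v(h)=\ip{v,hv}=\theta_0h_0+\sum_{i,j}\theta_j\tr h_j$ on $\ft$. Note that $\norm v^2=\theta_v(I)$. For any such form $\theta$, we write $\theta(g)=\theta_0\log|s|+\sum_{i,j}\theta_j\log|\det g_j|$.

Let $v$ be balanced. The polar decomposition gives
\begin{equation}\label{eq:D}
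 D(h)=\inf\{\ip{v,(e^{2K}-1-2K)v}:K\in h+\fs\text{ Hermitian}\}\geq0,\qquad F_v(0)=\norm v^2.
\end{equation}
Thus a balanced vector has minimal norm in its $\cS$-orbit \cite{KN79}. The function $F_v$ is convex: $\norm{ge^hv}^2$ is geodesically convex on the product of the symmetric space of $\cS$ with $\ft$, and we minimize over the first factor.

\subsection{Balanced vectors}

\begin{lem}\label{lem:rigid}
Let $v$ be balanced and suppose that $\gamma_v:=\min_{i,\,1\leq j<n_i}\theta^{(i)}_j>0$.
\begin{enumerate}
\item[(a)] The eigenvalues of $\rho_Y+RR^\dagger$ are $\theta_a+\dots+\theta_n$ for $a=1,\dots,n$.
\item[(b)] Every Hermitian $K\in h+\fs$, with $h\in\ft$, satisfies $\norm K\lesssim\norm h+\norm{Kv}/\sqrt{\gamma_v}$.
\item[(c)] Every $A\in\fs$ satisfies $\norm A\lesssim\norm{Av}/\sqrt{\gamma_v}$.
\end{enumerate}
\end{lem}

\begin{proof}
The spectrum of $Z_j^\dagger Z_j$ is that of $Z_jZ_j^\dagger$ with one more zero. By \eqref{eq:balanced} and induction, $Z_jZ_j^\dagger$ has eigenvalues $\theta_a+\dots+\theta_j$ for $1\leq a\leq j$. This gives (a), and shows that the singular values of $Z_j$ are at least $\sqrt{\gamma_v}$.

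Put $U_j=(Z_jZ_j^\dagger)^{-1/2}Z_j$. The sign function maps the Hermitian matrix $\left(\begin{smallmatrix}0&Z_j\\Z_j^\dagger&0\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}0&U_j\\U_j^\dagger&0\end{smallmatrix}\right)$, and it is $\gamma_v^{-1/2}$-Lipschitz on the spectrum of the former. Compare the commutators of these two matrices with $K_j\oplus K_{j+1}$, entry by entry in a common eigenbasis. This gives
\[
 \norm{K_jU_j-U_jK_{j+1}}\leq\gamma_v^{-1/2}\norm{K_jZ_j-Z_jK_{j+1}}\leq\gamma_v^{-1/2}\norm{Kv}=:b.
\]
Choose orthonormal bases successively so that $U_j=(\mathbf 1\ \ 0)$. Then $K_{j+1}$ is within $2b$ of $K_j\oplus(x)$ for a real number $x$. Taking traces shows $|x|\lesssim\norm h+b$. So $\norm{K_{j+1}}\leq\norm{K_j}+O(\norm h+b)$. Since $\norm{K_1}\leq\norm h$, (b) follows.

For (c), write $A=A'+\mathrm iA''$ with $A',A''\in\fs$ Hermitian. Since $\ip{v,[A',A'']v}=0$, we have $\norm{Av}^2=\norm{A'v}^2+\norm{A''v}^2$. Now apply (b).
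\end{proof}

When $\norm v\lesssim1$, we can therefore compute from $\gamma_v$ a power of two $\sigma\leq1/2$ with
\begin{equation}\label{eq:sigma}
 \sigma^2\leq\gamma_v\lesssim\sigma^2\qquad\text{and}\qquad\norm{Av}\geq\sigma\norm A\quad\text{for all }A\in\fs.
\end{equation}

\begin{lem}[Rebalancing]\label{lem:newton}
Let $v$ be balanced, with $\norm v\lesssim1$ and $\sigma$ as in \eqref{eq:sigma}. If $\norm{z-v}\leq\sqrt\kappa\,\sigma$, then Newton's method converges quadratically from $z$ to a balanced vector $\bar z=gz$. Here $g\in\cS$, both $g$ and $g^{-1}$ have operator norm at most $2$ on $\cV$, and $\norm{\bar z-z}\lesssim\norm{z-v}$.
\end{lem}

\begin{proof}
Let $B$ range over the Hermitian elements of $\fs$. Every $z$ within $O(\sqrt\kappa\sigma)$ of $v$ satisfies $\norm{Bz}\geq\norm{Bv}/2\geq\sigma\norm B/2$. The Newton step is $z'=e^Az$, where the Hermitian $A\in\fs$ solves $2\operatorname{Re}\ip{Bz,Az}=-\ip{z,Bz}$ for all $B$. Thus
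\[
 \lambda(z):=\norm{Az}=\sup_B\frac{|\ip{z,Bz}|}{2\norm{Bz}}.
\]
Expanding $\ip{z,Bz}$ around $v$ gives $\lambda(z)\lesssim\norm{z-v}$. Write $z'=z+Az+y$, so that $\norm y\lesssim\norm A\lambda\lesssim\lambda^2/\sigma$. Then
\[
 \ip{z',Bz'}=2\operatorname{Re}\ip{Bz,y}+\ip{z'-z,B(z'-z)}=O(\norm{Bz}\lambda^2/\sigma).
\]
Hence $\lambda(z')\lesssim\lambda(z)^2/\sigma$. The displacements sum to $O(\norm{z-v})$, so the iterates stay in the region considered. The norms $\norm A$ sum to $O(\sqrt\kappa)$.
\end{proof}

\subsection{The starting point and the potential}\label{sec:potential}

Assume that $\p\in\Delta(X)$. We use \cite[Propositions 2.5 and 2.9]{BFG18}, with the order of the coordinates reversed. They give a homogeneous polynomial $P$ with integer coefficients and degree $0<k\leq2^{\poly(N)}$ that does not vanish identically on $G\cdot X$ and satisfies
\[
 |P(Y)|\leq(n_1\cdots n_d\norm Y)^k,\qquad P(b\cdot Y)=P(Y)\prod_{i,a}(b^{(i)}_{aa})^{kp^{(i)}_a}
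\]
for all $Y$ and all lower triangular $b\in G$. Let $X'$ arise from $X$ by applying random integer matrices whose entries have $\poly(N)$ bits. By the Schwartz--Zippel lemma, with probability at least $3/4$ the matrices are invertible and $P(X')\neq0$. We condition on this event. Then $|P(X')|\geq1$, so
\begin{equation}\label{eq:cap}
 \norm{b\cdot X'}\geq(n_1\cdots n_d)^{-1}\prod_{i,a}|b^{(i)}_{aa}|^{p^{(i)}_a}\qquad\text{for all lower triangular }b\in G.
\end{equation}

Let $\pi_a=2(n+1-a)/(n(n+1))$. This is a probability vector with gaps at least $1/n^2$. Put $q_a=p_a+\eps\pi_a$ and $\pi_{n+1}=q_{n+1}=0$. The initial and final forms are
\[
 \theta^\circ_0=0,\quad\theta^\circ_j=\eps(\pi_j-\pi_{j+1}),\qquad\text{and}\qquad\theta^*_0=1,\quad\theta^*_j=q_j-q_{j+1}.
\]
Let $v^\circ$ have the components
\[
 Y=0,\qquad R=\diag(\sqrt{\eps\pi_a})_{a\leq n},\qquad Z_j=\Bigl(\diag\bigl(\sqrt{\eps(\pi_a-\pi_{j+1})}\bigr)_{a\leq j}\ \ 0\Bigr).
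\]
By \eqref{eq:balanced}, it is balanced with form $\theta^\circ$. The starting point $v_0$ arises from $v^\circ$ by rounding the square roots and replacing $Y$ by a rational multiple of $X'$ with norm in $[\xi/4,\xi/2]$. We round so that $\norm{v_0-v^\circ}\leq\xi$. Lemma~\ref{lem:newton} then provides a balanced vector in $\cS v_0$, with form $\theta^\circ+O(\xi)$.

Our potential is
\[
 \Gamma(v)=\norm v^2-\inf_{g\in\cG}\bigl(\norm{gv}^2-2\theta^*(g)\bigr)\in[0,\infty].
\]
Directly from the definition,
\begin{equation}\label{eq:cocycle}
 \Gamma(gv)=\Gamma(v)+\norm{gv}^2-\norm v^2-2\theta^*(g).
\end{equation}

\begin{lem}\label{lem:start}
We have $\Gamma(v_0)\lesssim L$. Moreover, let $v=gv_0$ be balanced, with $\norm v\lesssim1$, $\gamma_v\gtrsim\eps$ and $\Gamma(v)\leq\Gamma(v_0)+1$. Then $g$ and $g^{-1}$ have norm at most $\exp(O(L/\eps))$.
\end{lem}

\begin{proof}
Multiplying $g$ on the left by a unitary element, we may assume that all $g_j$ are lower triangular. Consider the following contributions $y$ to $\norm{gv_0}^2$, each with a weight $c$. Here $Y,R,Z_j$ are the components of $v_0$.
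\[
\begin{array}{c|c|c|c}
 y&\norm{gY}^2&|(g_n)_{aa}R_{aa}|^2&|(g_j)_{aa}(Z_j)_{aa}/(g_{j+1})_{aa}|^2\\[2pt]\hline
 c&1&\eps\pi_a&q_a-q_{j+1}
\end{array}
\]
Form $\sum c\log y$ and bound its first term from below by \eqref{eq:cap}. For $j<n$, the coefficient of $\log|(g_j)_{aa}|^2$ is $(q_a-q_{j+1})-(q_a-q_j)=\theta_j^*$. For $j=n$ it is $p_a+\eps\pi_a-(q_a-q_n)=\theta_n^*$. The coefficient of $\log|s|^2$ is $1$. Hence
\[
 \norm{gv_0}^2-2\theta^*(g)\geq\sum(y-c\log y)-O(L).
\]
Each term $y-c\log y$ is nonnegative, since $0<c\leq2$. This proves the first claim.

In the second claim, the left side is at most $\norm{v_0}^2+1$ by \eqref{eq:cocycle}. As $c\gtrsim\eps$, every $y$ is at least $\exp(-O(L/\eps))$. This bounds $|\det g_n|$ from below. From $\norm{g_nR}\lesssim1$ we get $\norm{g_n}\lesssim\eps^{-1/2}$. Together these bound $g_n^{-1}$. The upper and lower bounds on $\norm{gY}$ now bound $s^{\pm1}$. Finally, let $Z_j'$ be the components of $v$. Then $g_jZ_j=Z_j'g_{j+1}$ and $g_j^{-1}Z_j'=Z_jg_{j+1}^{-1}$. Both $Z_j$ and $Z'_j$ have right inverses of norm $O(\eps^{-1/2})$, so the bounds pass from $g_{j+1}$ to $g_j$.
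\end{proof}

\section{Evaluating the convex function}\label{sec:oracle}

Fix a balanced $v$ with $\norm v\lesssim1$, a number $\sigma$ as in \eqref{eq:sigma}, and $r=\kappa\sigma$.

A Hermitian $K\in\operatorname{Lie}\cG$ splits each $z\in\cV$ into eigenvectors, $z=\sum_xz_x$, where $x$ is the eigenvalue. Likewise $\ad K$ splits each $A\in\fs$ as $\sum_yA_y$. Both sums are orthogonal and have polynomially many terms, and $A_yz_x$ has eigenvalue $x+y$. For a function $m$ on $\RR$, we write
\[
 m(K)z=\sum_xm(x)z_x,\qquad m[A]=\sum_ym(y)A_y.
\]
For $\beta\geq1$, let $w_\beta(x)=\min\{\max\{e^x,1\},\beta\}$ and $W_\beta=w_\beta(K)$.

\begin{Algorithm}
\textbf{Input:} $v$, $h\in\ft$, and a cutoff $\beta_{\max}\geq4$.

\smallskip
$\textsc{Step}(\beta,\omega)$: Find $B\in\fs$ minimizing $\norm{W_\beta(u+Bu)-v}^2+\omega^2\norm B^2$. Fail if $\norm B>\sqrt\kappa$. Otherwise set $u\leftarrow e^Bu$.
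\begin{enumerate}
\item Find the Hermitian $K\in h+\fs$ minimizing $\norm{Kv}$. Set $u\leftarrow v$ and $\beta\leftarrow1$.
\item While $\beta<\beta_{\max}$, do the following round:
\begin{itemize}
\item Put $\beta'=\max\{2\beta,\sigma\beta^2\}$. If $\beta'>2\beta$, run $\textsc{Step}(\beta',\sigma\beta)$ (the \emph{predictor}).
\item Run $\textsc{Step}(\beta',r)$ (the \emph{corrector}) and set $\beta\leftarrow\beta'$.
\end{itemize}
\item Put $z=\min\{e^K,\beta\}u$. Fail if $\norm{z-v}>\sqrt\kappa\,\sigma$. Otherwise return $\bar z$ from Lemma~\ref{lem:newton}.
\end{enumerate}
\caption{Evaluation of $F_v(h)$}\label{alg:oracle}
\end{Algorithm}

All minimizations in Algorithm~\ref{alg:oracle} are linear least squares problems. The quantity $\sigma\beta$ doubles until it reaches $2$ and is squared afterwards. So there are at most $\log_2(1/\sigma)+\log_2\log_2\beta_{\max}+2$ rounds. Even for $\beta_{\max}=\norm{e^K}_{\rm op}$, this is logarithmic in $\norm K$.

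\begin{prp}[Evaluation]\label{prp:oracle}
Algorithm~\ref{alg:oracle} has the following properties.
\begin{enumerate}
\item[(a)] If $D(h)\leq2r^2$, then it does not fail, and $\norm K\lesssim\norm h+1$.
\item[(b)] If it does not fail, then $\bar z$ is a balanced vector in $\cS e^hv'$, and so $\norm{\bar z}^2=F_{v'}(h)$, where
\[
 \norm{v'-v}\leq\poly(N,1/\sigma,\log\beta_{\max})/\beta_{\max}.
\]
If $\beta_{\max}\geq\norm{e^K}_{\rm op}$, then $v'=v$.
\end{enumerate}
\end{prp}

The proof needs two lemmas. The first says that $e^K$ almost fixes some vector $\hat v\in\cS v$ near $v$, although $e^Kv$ itself may be enormous. The second says that the algorithm tracks $\hat v$ in stronger and stronger norms.

\subsection{An almost fixed vector}

\begin{lem}\label{lem:shadow}
Suppose that $D(h)\leq2r^2$. Let $K\in h+\fs$ be Hermitian and within distance $r$ of the minimizer of $\norm{Kv}$. Then $\norm K\lesssim\norm h+1$. Moreover, there is a skew-Hermitian $\hat B\in\fs$ such that $\hat v=e^{\hat B}v$ satisfies
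\begin{equation}\label{eq:r0}
 \sigma\norm{\hat B}+\norm{\hat v-v}+\norm{e^K\hat v-\hat v}\leq r_0,\qquad\text{where }r\leq r_0\lesssim r.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:D} there is a Hermitian $H\in h+\fs$ with $\sum_x(e^{2x}-1-2x)\norm{v_x}^2\leq3r^2$. In this proof, all decompositions refer to $H$. The function $e^{2x}-1-2x$ is at least $(e^x-1)^2$ everywhere, at least a constant times $x^2$ for $x\geq-2$, and at least $|x|$ for $x\leq-1$. Therefore
\begin{equation}\label{eq:tails}
 \norm{e^Hv-v}\lesssim r,\qquad|x|\,\norm{v_x}\lesssim r\ \ (x\geq-2),\qquad\sqrt{|x|}\,\norm{v_x}\lesssim r\ \ (x\leq-1).
\end{equation}
In particular $\norm{Hv}^2\lesssim r^2(1+\norm H)$, so Lemma~\ref{lem:rigid}(b) gives $\norm H\lesssim\norm h+1$.

Define a norm on $\fs$ by $|A|=\norm{Av}/\sigma$. Then $\norm A\leq|A|$ and $|[A,A']|\lesssim|A|\,|A'|$. Let $m$ be a function whose supremum norm and Lipschitz constant are bounded by an absolute constant. We have
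\[
 m[A]v-m(H)Av=\sum_{x,y}\bigl(m(y)-m(x+y)\bigr)A_yv_x.
\]
Since $\min\{|x|,1\}\leq2|e^x-1|$, this is $O(r\norm A)$ by \eqref{eq:tails}. Hence
\begin{equation}\label{eq:mult}
 |m[A]|\lesssim|A|.
\end{equation}

\emph{Step 1: $E=K-H$ satisfies $|E|\lesssim\kappa$.} It suffices to treat the exact minimizer $K$. Then $\operatorname{Re}\ip{Ev,Kv}=0$, so $\norm{Ev}^2=-\operatorname{Re}\ip{Ev,Hv}$. Let $m(y)$ be $(1+y)/2$ clipped to $[0,1]$, and put $E_+=m[E]$. Then $E=E_++E_+^\dagger$. Since $v$ is balanced and $[E_+,H]\in\fs$,
\[
 \ip{E_+^\dagger v,Hv}=\ip{v,E_+Hv}=\ip{Hv,E_+v}.
\]
It follows that
\[
 \norm{Ev}^2\leq2|\ip{E_+v,Hv}|\leq2\sum_x\norm{(E_+v)_x}\,|x|\,\norm{v_x}.
\]
The terms with $x\geq-2$ are $O(r\norm{Ev})$, by \eqref{eq:tails} and \eqref{eq:mult}. Let $x<-2$. Since $m(y)=0$ for $y\leq-1$, only components $v_{x'}$ with $x'\leq x+1\leq x/2$ contribute to $(E_+v)_x$. So $\norm{(E_+v)_x}\lesssim\norm Er/\sqrt{|x|}$. The term is thus $O(r^2\norm E)$, which is again $O(r\norm{Ev})$. Hence $\norm{Ev}\lesssim r$. This also gives the bound on $\norm K$.

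\emph{Step 2: conjugating away the components $E_y$ with $|y|>2$.} Let $\chi(y)$ be $2-|y|$ clipped to $[0,1]$, and let $b(y)=(\chi(y)-1)/y$, with $b(0)=0$. For Hermitian $S\in\fs$, put $B=b[S]$. As $b$ is odd, $B$ is skew-Hermitian. Also $[H,B]=\chi[S]-S$. Consequently
\[
 e^{-B}Ke^B=H+\chi[S]+\bigl(E-S+Q(S)\bigr),\qquad Q(S)=[E,B]+\sum_{j\geq2}\frac{(-\ad B)^{j-1}[K,B]}{j!}.
\]
Let $|S|\leq2|E|$. By \eqref{eq:mult}, both $B$ and $[K,B]=\chi[S]-S+[E,B]$ are $O(|E|)$ in the norm $|\cdot|$. So $|Q(S)|\lesssim|E|^2$, and hence $|Q(S)|\leq|E|$. The element $Q(S)$ is Hermitian and continuous in $S$. By Brouwer's theorem, there is an $S$ in this ball with $S=E+Q(S)$. For this $S$, put $\hat B=b[S]$ and $E'=\chi[S]$. Then
\[
 e^{-\hat B}Ke^{\hat B}=H+E',\qquad|\hat B|\lesssim\kappa,\qquad\norm{\hat v-v}\leq\norm{\hat Bv}\lesssim r.
\]

\emph{Step 3: the vector is almost fixed.} Put $a(t)=e^{t(H+E')}e^{-tH}$ for $0\leq t\leq1$. Then $a'(t)=a(t)E_t'$, where $E'_t=\sum_ye^{ty}\chi(y)S_y$. By \eqref{eq:mult}, $|E_t'|\lesssim\kappa$. So $\norm{a(t)}_{\rm op}\leq2$ and $\norm{a(1)v-v}\lesssim r$. As $e^{\hat B}$ is unitary,
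\[
 \norm{e^K\hat v-\hat v}=\norm{a(1)e^Hv-v}\leq2\norm{e^Hv-v}+\norm{a(1)v-v}\lesssim r.\qedhere
\]
\end{proof}

\subsection{Tracking the almost fixed vector}

Keep the assumptions of Lemma~\ref{lem:shadow}. Decompositions now refer to $K$. Define
\[
 \norm z_\beta=\norm{W_\beta z},\qquad\norm A_\beta=\norm{w_\beta[A]}.
\]
These norms are continuous and nondecreasing in $\beta$, and are the usual norms for $\beta=1$. We collect some estimates, \emph{all uniform in $\beta$ and $K$}.

Since $|w_\beta(x)-1|\leq|e^x-1|$, \eqref{eq:r0} gives $\norm{W_\beta\hat v-v}\leq r_0$. Since $w_\beta(x+y)\leq w_\beta(x)w_\beta(y)$,
\begin{equation}\label{eq:alg}
 \norm{Az}_\beta\lesssim\norm A_\beta\norm z_\beta,\qquad
 \norm{e^Az-z-Az}_\beta\lesssim\norm A_\beta\norm{Az}_\beta\quad\text{if }\norm A_\beta\leq\sqrt\kappa.
\end{equation}
Next, $|w_\beta(x+y)-w_\beta(y)|\leq w_\beta(y)|e^x-1|$. Apply this to each term $A_y\hat v_x$. This gives the first estimate in
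\begin{equation}\label{eq:coercive}
 W_\beta A\hat v=w_\beta[A]\hat v+O(r\norm A_\beta),\qquad\norm{A\hat v}_\beta\geq\tfrac\sigma2\norm A_\beta\qquad(A\in\fs).
\end{equation}
The second follows from the first, because the unitary translate $\hat v$ of $v$ also satisfies $\norm{A\hat v}\geq\sigma\norm A$.

Finally, let $u=e^A\hat v$ with $A\in\fs$, and suppose that $\norm A\lesssim\kappa$ and $\norm{u-\hat v}_\beta\lesssim r$. Then
\begin{equation}\label{eq:inverse}
 \tfrac\sigma2\norm A_\beta\leq\norm{A\hat v}_\beta\leq2\norm{u-\hat v}_\beta.
\end{equation}
Indeed, \eqref{eq:alg} and \eqref{eq:coercive} give this for each $\beta_1\in[1,\beta]$ with $\norm A_{\beta_1}\leq\sqrt\kappa$. For such $\beta_1$ it implies $\norm A_{\beta_1}\lesssim\kappa$. By continuity, $\norm A_{\beta_1}$ never reaches $\sqrt\kappa$.

\begin{lem}\label{lem:track}
No call to \textsc{Step} fails. At the start and after every round,
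\begin{equation}\label{eq:inv}
 u=e^A\hat v,\qquad A\in\fs,\qquad\norm{u-\hat v}_\beta\leq3r_0,\qquad\norm A_\beta\leq12r_0/\sigma.
\end{equation}
\end{lem}

\begin{proof}
At the start, take $A=-\hat B$. Now assume \eqref{eq:inv} at the beginning of a round. We first show that the input $u_1$ of the corrector satisfies
\begin{equation}\label{eq:rough}
 u_1=e^{A_1}\hat v,\qquad A_1\in\fs,\qquad\norm{A_1}\lesssim\kappa,\qquad\norm{u_1-\hat v}_{\beta'}\lesssim r.
\end{equation}
If $\beta'=2\beta$, this is clear, since $u_1=u$ and $w_{\beta'}\leq2w_\beta$.

\emph{Predictor.} Let $\beta'=\sigma\beta^2>2\beta$. Define $A'\in\fs$ by $w_{\beta'}[A']=w_\beta[A]$. By \eqref{eq:coercive}, $W_{\beta'}A'\hat v$ and $W_\beta A\hat v$ differ by $O(\kappa r)$. With \eqref{eq:inverse} and \eqref{eq:alg}, this gives $\norm{e^{A'}\hat v-\hat v}_{\beta'}\lesssim r$.

The elements $A$ and $A'$ differ only in components with $e^y>\beta$. There $\norm{A'_y}\leq\norm{A_y}\leq\norm A_\beta/\beta$. Hence $e^{A'}\hat v=e^{B_0}u$ for some $B_0\in\fs$ with $\norm{B_0}\lesssim\kappa/\beta$. For every $B$ with $\norm B\lesssim\kappa/\beta$,
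\begin{equation}\label{eq:second}
 \norm{e^Bu-u-Bu}_{\beta'}\lesssim\beta'\norm B^2\lesssim\sigma\kappa^2=\kappa r.
\end{equation}
Since also $\sigma\beta\norm{B_0}\lesssim r$, the objective of the predictor is $O(r^2)$ at $B_0$. Its minimizer $B$ therefore satisfies $\norm B\lesssim\kappa/\beta$ and $\norm{W_{\beta'}(u+Bu)-v}\lesssim r$. Applying \eqref{eq:second} to this $B$ proves \eqref{eq:rough} for $u_1=e^Bu$.

\emph{Corrector.} By \eqref{eq:rough} and \eqref{eq:inverse}, $\norm{A_1}_{\beta'}\lesssim\kappa$ and $\norm{A_1\hat v}_{\beta'}\lesssim r$. By \eqref{eq:alg}, also $\norm{A_1u_1}_{\beta'}\lesssim r$. Since $\hat v=e^{-A_1}u_1$, \eqref{eq:alg} gives $\norm{u_1-A_1u_1-\hat v}_{\beta'}\lesssim\kappa r$. Comparing with $-A_1$, we see that the minimizer $B$ satisfies
\[
 \norm{W_{\beta'}(u_1+Bu_1)-v}\leq r_0+O(\kappa r).
\]
In particular $\norm{Bu_1}_{\beta'}\lesssim r$. On the other hand,
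\[
 \norm{Bu_1}_{\beta'}\geq\norm{B\hat v}_{\beta'}-O(r\norm B_{\beta'})\geq\tfrac\sigma4\norm B_{\beta'}.
\]
So $\norm B_{\beta'}\lesssim\kappa$. By \eqref{eq:alg}, $\norm{e^Bu_1-\hat v}_{\beta'}\leq2r_0+O(\kappa r)<3r_0$. We can write $e^Be^{A_1}=e^{A_2}$ with $A_2\in\fs$ and $\norm{A_2}\lesssim\kappa$. Then \eqref{eq:inverse} gives $\norm{A_2}_{\beta'}\leq12r_0/\sigma$. This restores \eqref{eq:inv} with the same constants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:oracle}]
For (a), only the final test remains to be checked. The number $\min\{e^x,\beta\}$ is at most $w_\beta(x)$ and lies between $1$ and $e^x$. So by \eqref{eq:r0} and \eqref{eq:inv},
\[
 \norm{z-v}\leq\norm{u-\hat v}_\beta+\norm{e^K\hat v-\hat v}+\norm{\hat v-v}\leq4r_0<\sqrt\kappa\,\sigma.
\]
For (b), write $z=e^Ku'$ with $u'=\min\{1,\beta e^{-K}\}u$. The vectors $u$ and $u'$ differ only in components with $e^x>\beta$, and there $u_x=z_x/\beta$. So $\norm{u'-u}\lesssim1/\beta$, and $u'=u$ if $\beta\geq\norm{e^K}_{\rm op}$. We have $u=gv$, where $g\in\cS$ is the product of the factors $e^B$. The inverse of each factor has operator norm at most $2$, so $\norm{g^{-1}}_{\rm op}\leq\poly(1/\sigma,\log\beta_{\max})$. Take $v'=g^{-1}u'$, and note that $e^K\in\cS e^h$.
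\end{proof}

\section{Analysis of Algorithm~\ref{alg:main}}\label{sec:analysis}

We first assume exact computations, and remove this assumption in Section~\ref{sec:bits}. Using Lemma~\ref{lem:start}, fix a number $\Gamma_{\max}\lesssim L$ with $\Gamma_{\max}\geq100(\Gamma(v_0)+2)$. Put $\Lambda=N^c\,\Gamma_{\max}/\eps$, where $c$ is a large constant.

\subsection{Scaling step}

Program \eqref{eq:program} maximizes a linear function over the convex body
\[
 \{(h,y):\norm h\leq\Lambda,\ D(h)\leq y\leq r^2\}.
\]
Since $D(h)\lesssim\norm h^2$ for $\norm h\leq r$, this body contains a ball of radius $\gtrsim r^2$ around $(0,r^2/2)$. Proposition~\ref{prp:oracle} with $\beta_{\max}\geq\norm{e^K}_{\rm op}$ is a membership oracle for it: the algorithm either computes $D(h)$ or fails, and failure implies $D(h)>r^2$. We also reject $h$ if $\norm K$ exceeds the bound in part (a).

Given known inner and outer balls and a weak membership oracle, the ellipsoid method solves the weak optimization problem in time polynomial in the dimension and in the encoding lengths of the data \cite[Corollary 4.3.11]{GLS88}. Moving its output slightly towards the center makes it feasible. So a stage needs $\poly(N,L)$ evaluations, each to accuracy $\exp(-\poly(N,L))$.

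\begin{prp}[Progress per stage]\label{prp:progress}
Suppose that a stage moves from $v$ to $v^+$, with $\Gamma(v)\leq\Gamma_{\max}$, $\tau\leq1$ and $\xi\leq r^2/2$. Then there is a $\tau'\in(0,\tau]$ such that
\begin{equation}\label{eq:move}
 \norm{\theta_{v^+}-(1-\tau')\theta_v-\tau'\theta^*}\leq\tau'\eps N^{-c}+O(\sqrt\xi).
\end{equation}
Moreover, $\Gamma(v^+)\leq\Gamma(v)+\xi/\tau$. If $\tau'<\tau/2$, then $\Gamma(v^+)\leq\Gamma(v)-\sqrt\gamma/2$.
\end{prp}

\begin{proof}
Put $\varphi=\theta^*-\theta_v$ and $J=2\tau\varphi-D$. Let $J^*$ be the optimal value of \eqref{eq:program}, and let $h$ be the point found. Since $D\geq0$ and $\tau\leq1$, the definition of $\Gamma$ gives
\[
 J/\tau\leq2\varphi-D\leq\Gamma(v)\qquad\text{on all of }\ft.
\]
The origin is strictly feasible. So there are multipliers $\lambda,\nu\geq0$ such that $\mathcal L=J-\lambda D-\nu\norm\cdot$ has maximum $J^*-\lambda r^2-\nu\Lambda$ on $\ft$. As $\mathcal L(0)=0$, we get
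\[
 J^*\geq\lambda r^2,\qquad\nu\leq J^*/\Lambda\leq\tau\eps N^{-c}.
\]
Since $h$ is feasible and $J(h)\geq J^*-\xi$, we also have $\mathcal L(h)\geq\max\mathcal L-\xi$.

Put $\tau'=\tau/(1+\lambda)$. For $k\in\ft$ with $\norm k=\sqrt\xi$,
\begin{equation}\label{eq:smooth}
 F_v(h+k)\leq\norm{e^kv^+}^2=F_v(h)+2\theta_{v^+}(k)+O(\xi).
\end{equation}
Insert this into $\mathcal L(h+k)-\mathcal L(h)\leq\xi$ and divide by $1+\lambda$. The result is
\[
 2(\tau'\varphi-\theta_{v^+}+\theta_v)(k)\leq\tau'\eps N^{-c}\sqrt\xi+O(\xi).
\]
Maximizing over $k$ proves \eqref{eq:move}. By \eqref{eq:cocycle},
\begin{equation}\label{eq:drop}
 \Gamma(v)-\Gamma(v^+)=2\varphi(h)-D(h)\geq J(h)/\tau\geq(\lambda r^2-\xi)/\tau.
\end{equation}
If $\tau'<\tau/2$, then $\lambda>1$, and the right side is at least $r^2/(2\tau)=\sqrt\gamma/2$.
\end{proof}

\subsection{The number of stages}\label{sec:count}

We show that a suitable $T=O(L/\sqrt\gamma)$ suffices. Start with $t=0$, and replace $t$ by $t+\tau'(1-t)$ in each stage. We claim that throughout,
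\begin{equation}\label{eq:path}
 \norm{\theta_v-(1-t)\theta^\circ-t\theta^*}\leq2\eps N^{-c},\qquad\Gamma(v)\leq\Gamma(v_0)+1.
\end{equation}
While \eqref{eq:path} holds, $\norm v\lesssim1$. For $1\leq j<n$, the number $\theta_j$ is then within $\eps/(2n^2)$ of $t(p_j-p_{j+1})+\eps(\pi_j-\pi_{j+1})$. So $t\delta+\eps\lesssim\gamma_v\leq2(\delta+\eps)$. Since $(t+\eps)(\delta+\eps)\leq3(t\delta+\eps)$, and $\kappa$ is now a fixed inverse polynomial,
\[
 (t+\eps)\sqrt\gamma\lesssim\tau\leq1.
\]
Thus Proposition~\ref{prp:progress} applies. By \eqref{eq:move}, the first quantity in \eqref{eq:path} is at most $\eps N^{-c}+O((k+1)\sqrt\xi)$ after $k$ stages. The potential increases by at most $\xi/\tau\lesssim\xi\eps^{-3/2}$ per stage. For large $c_2$, this proves \eqref{eq:path} for all $T$ stages by induction.

Call a stage \emph{short} if $\tau'<\tau/2$, and \emph{long} otherwise. Since $\Gamma\geq0$, there are at most $2\Gamma_{\max}/\sqrt\gamma$ short stages. A long stage with $t\leq1/2$ multiplies $t+\eps$ by at least $1+\sqrt\gamma/\poly(N)$. A long stage with $t\geq1/2$ multiplies $1-t$ by at most $1-\sqrt\gamma/\poly(N)$. So after $O(L/\sqrt\gamma)$ stages, $1-t\leq\eps N^{-c}$.

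At that point $\theta_v=\theta^*+O(\eps N^{-c})$. For large $c$, Lemma~\ref{lem:rigid}(a) shows that $\spec(\rho_Y+RR^\dagger)$ is within $\eps$ of $q$ in the $\ell^1$-norm. Also $\norm Y^2\geq1-\eps$, so $\tr RR^\dagger\leq3\eps$. Removing the positive semidefinite matrix $RR^\dagger$ changes the spectrum by exactly its trace in the $\ell^1$-norm. As $\norm{q-p}_1=\eps$, the marginals of $Y$ are $5\eps$-close to $\p$. The tensor $Y$ is a scaling of $X$, since scalars can be absorbed into one factor of $G$. Running the algorithm with $\eps/10$ leaves room for an approximate final test.

\subsection{Arithmetic and bit complexity}\label{sec:bits}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We store an element $g\in\cG$ with Gaussian rational entries and compute each vector as $gv_0$. So the vectors lie exactly in the orbit of $v_0$. Choose $\eta=\exp(-\poly(N,L))$ so small that errors of size $\poly(N/\eps)\,\eta$ are far below $\xi$ and below every tolerance requested by the ellipsoid method. Call such errors \emph{negligible}. Since $\log F_v$ is $O(1)$-Lipschitz, a negligible change of $h$ is harmless. Three modifications make all operations rational.

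First, we stop Newton's method at accuracy $\eta$, using Taylor polynomials for its exponentials. In the analysis, $v$ is the limit of the exact iteration from the stored vector. The stored vector is then $e^Cv$, with $C\in\fs$ negligible. Using it in Algorithm~\ref{alg:oracle} changes $K$ negligibly, which Lemma~\ref{lem:shadow} allows. It also replaces $v$ as starting point and as reference vector in \textsc{Step}. For Lemma~\ref{lem:track}, this only requires doubling $r_0$.

Second, we diagonalize the blocks of $K$ to accuracy $\eta$, which takes $\poly(N,L)$ bit operations. We replace $K$ by a negligibly different Hermitian element with $e^K=U\Sigma U^\dagger$. Here $U$ is a product of rational Householder reflections, and $\Sigma$ is diagonal. The entries of $\Sigma$ are floating point numbers whose mantissas and exponents have $\poly(N,L)$ bits, so they can be formed by repeated squaring. This changes $h$ negligibly. Now $e^K$ and all $W_\beta$ have Gaussian rational entries, and each least squares problem is solved exactly.

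Third, in \textsc{Step} we replace $e^B$ by its Taylor polynomial of degree $O(\log(1/\eta))$. This multiplies $u$ by an extra factor $e^C$, where $C$ is a power series in $B$ with no terms of lower degree. As $\norm B\leq\sqrt\kappa$, $\norm C$ is negligible. If $D(h)\leq2r^2$, then even $\norm C_{\beta'}$ is negligible, with the weighted norm extended to all of $\operatorname{Lie}\cG$. For the predictor, this follows from $\norm C_{\beta'}\leq\beta^2\norm C$ and $\norm B\lesssim\kappa/\beta$. For the corrector, it follows from $\norm B_{\beta'}\lesssim\kappa$ and the bound $\norm{AB}_{\beta'}\lesssim\norm A_{\beta'}\norm B_{\beta'}$ for matrix products. So the extra factor changes $u$ negligibly in $\norm\cdot_{\beta'}$, and the proof of Lemma~\ref{lem:track} has room for this. The scalar part of $C$ commutes with everything. Up to a unitary factor, it amounts to another negligible change of $h$.

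Since $\norm K\lesssim\Lambda$, an evaluation has $O(L)$ rounds and uses $\poly(N,L)$ arithmetic operations. With Section~\ref{sec:count}, this gives the first bound.

For the second bound, use Lemma~\ref{lem:start}, \eqref{eq:path} and $\norm K\lesssim\Lambda$. They show that all group elements that occur, their inverses, and all weights $\beta$ are bounded by $e^Q$, where $Q=\poly(N,L)/\eps$. After each update, round $g$ to $O(Q+\log(1/\eta))$ binary places. This is one more factor $e^C$ with $\norm C_{\beta'}$ negligible. With fraction-free elimination, all intermediate numbers then have $\poly(N,L)/\eps$ bits. Fast integer arithmetic makes the cost of each operation nearly linear in this length.

Finally, we stop any run that exceeds these time bounds. This can only happen if the instance is infeasible or the random start is bad.
\end{proof}

\section{Extension to the quantum marginal problem}\label{sec:qmp}

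For Problem~\ref{prb:qmp} we may leave the orbit. We therefore stop Algorithm~\ref{alg:oracle} at a cutoff with polynomially many bits. It then evaluates $F_{v'}$ for some $v'$ very close to $v$. For special $v$, this can be far from $F_v$. We prevent that by adding a little noise in each stage, and we show that the noise does not harm the potential.

\subsection{Random perturbations}

\begin{lem}\label{lem:noise}
Let $\norm z\lesssim1$, let $x$ be uniform in the ball of radius $\xi$ around $z$ in $\cV$, and let $0<\eta<\xi$.
\begin{enumerate}
\item[(a)] $\mathbb E\,\Gamma(x)\leq\Gamma(z)+\xi^2$.
\item[(b)] There is a $\zeta=\exp(-\poly(N,\log\frac1\eta))$ for which the following holds with probability at least $1-\eta$. Each of the functions $x'\mapsto\min\{\Gamma(x'),1/\xi\}$ and $x'\mapsto\min\{F_{x'}(h),1/\xi\}$, for all $\norm h\leq2\Lambda$, varies by at most $\eta$ on the ball $\norm{x'-x}\leq\zeta$.
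\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be the common denominator of $\theta^*$. Then $\ell\theta^*(g)=\log|\psi(g)|$ for a character $\psi$ of $\cG$. Let $\mathcal H$ be the identity component of $\ker\psi$. It is a connected reductive group that is closed under adjoints. Put $\operatorname{cap}(x)=\inf_{g\in\mathcal H}\norm{gx}$ and $a=\theta^*(I)$. Since $\sum_jj\theta^*_j=1+\eps$ for each $i$, we have $1\leq a\lesssim1$. Thus $\cG=\mathcal H\exp(\CC I)$. Minimizing over the second factor gives
\begin{equation}\label{eq:gamma}
 \Gamma(x)=\norm x^2-2a\log\operatorname{cap}(x)+a\log a-a.
\end{equation}

(a) Let $\Pi_k$ be the orthogonal projection onto the $\mathcal H$-invariants in $\cV^{\otimes k}$. Invariance gives $\norm{\Pi_kx^{\otimes k}}^{1/k}\leq\operatorname{cap}(x)$. By the main theorem of \cite{FW20}, the limit superior of the left side equals $\operatorname{cap}(x)$. So $\log\operatorname{cap}$ is a supremum of plurisubharmonic functions, and $\mathbb E\log\operatorname{cap}(x)\geq\log\operatorname{cap}(z)$. Also $\mathbb E\norm x^2\leq\norm z^2+\xi^2$. Now use \eqref{eq:gamma}.

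(b) Fix $h$ and a threshold $y$. Consider the sets $\{x:F_x(h)<y\}$ and $\{x:\operatorname{cap}(x)<y\}$. In the second we may replace $\mathcal H$ by $\ker\psi$, whose components differ by unitary scalars. Each set is then defined by an existential formula over $\RR$ with $\poly(N)$ variables and polynomials, of degree at most $\exp(\poly(N,L))$. The numbers $e^h$ and $y$ enter only as coefficients. By quantifier elimination \cite[Chapter 14]{BPR06}, the set is described by the signs of $\exp(\poly(N,L))$ nonzero polynomials of degree $\exp(\poly(N,L))$. Its boundary lies in the zero set of their product.

Let a nonzero polynomial of degree $k$ on $\RR^m$ be given, and let $\zeta\leq\xi/((4k+1)m)$. By \cite[Theorem 1.1]{BL21}, a uniform point in a ball of radius $\xi$ is within $\zeta$ of its zero set with probability at most $16emk\zeta/\xi$.

We apply this to finitely many sets. The function $\min\{F_x(h),1/\xi\}$ is $O(1/\xi)$-Lipschitz in $h$, so it suffices to let $h$ range over a net of mesh $\eta\xi/\poly(N)$. For $F_x(h)$ and for $2a\log\operatorname{cap}(x)$, take thresholds spaced $\eta/10$ apart in an interval of length $O(1/\xi)$. This gives $\exp(\poly(N,\log\frac1\eta))$ sets. For suitable $\zeta$, with probability at least $1-\eta$ the ball around $x$ meets none of their boundaries. With \eqref{eq:gamma}, this proves (b).
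\end{proof}

\subsection{Proof of Theorem~\ref{thm:qmp}}

The results of \cite{BFG18} used in Section~\ref{sec:potential} also hold for the space of all tensors in place of an orbit. So \eqref{eq:cap} holds with probability at least $3/4$ for a random integer tensor $X'$ whose entries have $\poly(N)$ bits. Build $v_0$ from this $X'$. Take $\eta$ as in Section~\ref{sec:bits} and $\zeta\leq\eta$ as in Lemma~\ref{lem:noise}. Run Algorithm~\ref{alg:main} with two changes.
\begin{itemize}
\item At the start of a stage, replace the current balanced vector by a uniform point $x$ in the ball of radius $\xi$ around it. Let $v=\bar x$ be given by Lemma~\ref{lem:newton}.
\item In Algorithm~\ref{alg:oracle}, use a cutoff $\beta_{\max}=\exp(\poly(N,L))$ for which Proposition~\ref{prp:oracle}(b) gives $\norm{v'-v}\leq\zeta/4$.
\end{itemize}

\emph{Precision.} An evaluation consists of $O(L)$ calls to \textsc{Step}, all with $\omega\geq r$. Each is a Lipschitz function of its data, with constant $\poly(N,\beta_{\max},1/r)$. So $\poly(N,L)$ bits of working precision give a rational $\tilde u$ within $\beta^{-2}$ of the exact final $u$. We \emph{define} $z=\min\{e^K,\beta\}\tilde u$, where $K\in h+\fs$ is a rational approximation of the minimizer. The proof of Proposition~\ref{prp:oracle} applies to this $z$, with $\norm{v'-v}\leq\zeta/2$. From $K$ and $\tilde u$, the vectors $z$ and $\bar z$ can be computed to any polynomial number of bits. So precision is not lost from one stage to the next. The algorithm reads only polynomially many bits of the noise, while the analysis uses its exact value. Thus a stage costs $\poly(N,L)$ bit operations.

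\emph{Progress.} Call a stage \emph{good} if the event in Lemma~\ref{lem:noise}(b) occurs. All stages are good with probability at least $1-T\eta\geq0.99$. Consider a good stage with $\Gamma(x)\leq\Gamma_{\max}$. Rebalancing does not increase $\Gamma$. Write $v=gx$ as in Lemma~\ref{lem:newton}. Every $v'$ that occurs is $gx'$ with $\norm{x'-x}\leq\zeta$. Both $F_x$ and $\Gamma(x)-\norm x^2$ are invariant under $\cS$. So $\Gamma(v')=\Gamma(v)+O(\eta)$, and $F_{v'}(h)=F_v(h)+O(\eta)$ whenever $\norm h\leq2\Lambda$ and one of these two values is $O(1)$.

Hence all evaluations in the stage are accurate for the single convex function $F_v$, and the ellipsoid method applies. The upper bound on $F_v(h+k)$ in \eqref{eq:smooth} and the identity in \eqref{eq:drop} hold up to $O(\eta)$. So Proposition~\ref{prp:progress} holds up to a negligible error in $\Gamma$. The noise changes $\theta_v$ by only $O(\xi)$, which is absorbed in \eqref{eq:move}.

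\emph{Number of stages.} Let $x_k$ be the noisy vector of stage $k$, and let $s_k$ count the earlier short stages. Consider
\[
 M_k=\Gamma(x_k)+s_k\sqrt\gamma/2+(T-k)/T.
\]
Freeze this process once it exceeds $\Gamma_{\max}$. If a stage that is not good comes first, set the process to zero afterwards. By Lemma~\ref{lem:noise}(a) and the preceding paragraph, it is a nonnegative supermartingale, since the errors $\xi^2+\xi/\tau+O(\eta)$ are below $1/T$. Its initial expectation is at most $\Gamma(v_0)+2\leq\Gamma_{\max}/100$. By the maximal inequality, it stays at most $\Gamma_{\max}$ with probability at least $0.99$.

Suppose that this happens and all stages are good. Then $\Gamma(x_k)\leq\Gamma_{\max}$ for all $k$, and there are at most $2\Gamma_{\max}/\sqrt\gamma+1$ short stages. These are the only facts about $\Gamma$ needed in Section~\ref{sec:count}. So the final tensor has marginals $5\eps$-close to $\p$, and we output a rational approximation of it. The total success probability exceeds $1/2$, and replacing $\eps$ by $\eps/10$ completes the proof.\qed

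\end{document}
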